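\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bg}{\mathbf g}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fin}{\mathrm{fin}}
\numberwithin{equation}{section}

\begin{document}
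\title{Mass equidistribution for Kudla lifts on compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of results}

The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} has a holomorphic counterpart, which predicts that the mass of a Hecke eigenform spreads out evenly as its weight grows. For the modular curve, with $z=x+iy$ and $\mu$ the hyperbolic probability measure, this is the following theorem.

\begin{theorem}[Holowinsky--Soundararajan \cite{HS}]\label{thm:HS}
Let $f$ run through $L^2$-normalized Hecke cusp forms of weight $k\to\infty$ on $\SL_2(\Z)$. Then the measures $y^k|f(z)|^2d\mu$ converge weakly to $\mu$.
\end{theorem}

Theorem \ref{thm:HS} was carried over to $\GL_2$ over number fields by Marshall \cite{Ma} and Nelson \cite{N1}, and the case of CM forms had been treated earlier by Sarnak \cite{Sa}. These proofs use Fourier expansions at a cusp or a formula for triple products in terms of $L$-values. Outside of $\GL_2$ much less is known. For Siegel modular forms, Cogdell and Luo \cite{CL} proved equidistribution on average over a basis. Individual Saito--Kurokawa lifts were handled by J\"a\"asaari, Lester, and Saha \cite{JLS}, and forms of half-integral weight by Lester and Radziwi\l\l{} \cite{LR}, in both cases under the Generalized Riemann Hypothesis and with the help of a cusp. Lindenstrauss's method \cite{Lin} does work on compact quotients, but it needs invariance under the geodesic flow, which is not available for holomorphic forms.

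In this paper we prove mass equidistribution, unconditionally and with a power saving, for a family of eigenforms on \emph{compact} Shimura varieties of any dimension $n\geq3$. Let $E$ be a CM field whose totally real subfield $E_0$ has degree $d\geq2$. Let $V$ be a hermitian space over $E$ of signature $(n,1)$ at the first infinite place and $(n+1,0)$ at the others. The Shimura variety $X$ of $\U(V)$ of a fixed level is a finite union of compact quotients of the unit ball $\B\subset\C^n$, and $\mu$ now denotes its invariant probability measure. A modular form $F$ of weight $k$ is given on each copy of $\B$ by a holomorphic function $F^\flat$, and $|F|:=(1-|z|^2)^{\frac k2}|F^\flat(z)|$ is a function on $X$. We write $\|F\|$ for its norm in $L^2(\mu)$.

A theta lift going back to Kudla \cite{Ku1} attaches such a form $F$ to a Hilbert newform $f$ over $E_0$ of weight $(k+1-n,n+1,\dots,n+1)$ and a compatible Hecke character $\xi$ of $E$ (see Section \ref{sec:lifts} for the definition). Throughout, $k$ is even, $f$ does not have CM by $E$, and all levels are fixed. Let $S$ be the finite set of primes at which any of the data ramifies. The primes in $S$ contribute a product of local integrals $Z=Z(f,\xi)\geq0$ to $\|F\|^2$ (see \eqref{eqn:Z}). It depends only on the components of $f$ and $\xi$ at $S$, and $F\neq0$ if and only if $Z\neq0$.

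We measure the mass near a point with the averaging operators
\[
A_\sigma u(\gamma0):=\frac{\Gamma(\sigma+1)}{\pi^n\Gamma(\sigma-n+1)}\int_\B u(\gamma w)\left(1-|w|^2\right)^{\sigma-n}dw\qquad(\gamma\in\U(n,1),\ \sigma\geq n),
\]
where $dw$ is Lebesgue measure. They are self-adjoint on $L^2(\mu)$, they fix the constants, and $A_\sigma u\to u$ uniformly as $\sigma\to\infty$ for continuous $u$ on $X$.

\begin{theorem}\label{thm:main}
Suppose that $n\geq3$. There exists $\delta>0$ such that, for every sufficiently large fixed $\sigma$ and every non-zero Kudla lift $F$ of weight $k$, we have uniformly on $X$
\[
\frac{A_\sigma|F|^2}{\|F\|^2}=1+O\!\left(\frac{k^{-\delta}}{Z}\right).
\]
If $n\geq4$, then any $\delta<\frac14$ is admissible.
\end{theorem}

Call a sequence of lifts with $k\to\infty$ \emph{non-degenerate} if $Z$ is bounded away from zero along it.

\begin{remark}
Any sequence of non-zero lifts with $k\to\infty$ whose components at $S$ range over a finite set is non-degenerate. For $n\geq4$ the local dual pairs at $S$ are in the stable range, so that for any prescribed components at $S$ the theta kernel can be chosen with $Z\neq0$ (see \cite{Li}).
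\end{remark}

\begin{corollary}\label{cor:mass}
Along a non-degenerate sequence, the measures $\|F\|^{-2}|F|^2d\mu$ converge weakly to $\mu$. For each fixed Laplace eigenfunction $u$ on $X$ we have
\[
\frac1{\|F\|^2}\int_Xu|F|^2d\mu=\int_Xu\,d\mu+O_u\!\left(k^{-\delta}\right).
\]
\end{corollary}

Shiffman and Zelditch \cite{SZ} and Rudnick \cite{Ru} showed that the mass of a holomorphic section governs its zeros. In our setting this gives the following.

\begin{corollary}\label{cor:zeros}
Along a non-degenerate sequence, the currents of integration over the zero divisors satisfy
\[
\frac1k[\operatorname{div}F]\longrightarrow\omega_\B:=-\frac{i}{2\pi}\partial\overline\partial\log\left(1-|z|^2\right).
\]
\end{corollary}

\begin{remark}
We do not prove equidistribution for eigenforms on $X$ which are not lifts, and our method does not reach $n=2$.
\end{remark}

The proof rests on an exact formula, Lemma \ref{lem:key}. It expresses $A_\sigma|F|^2$ through periods, against $f\otimes\overline f$, of translates of a theta function on $\U(2,2)$ which does not depend on $k$. For $n\geq4$ it is enough to control how far these translates enter the cusp, while for $n=3$ we also need cancellation. Nelson \cite{N2} used the theta correspondence to study the mass of forms on compact quotients of quaternion groups, on average over a family. Our treatment of the cusp is in the spirit of Eskin, Margulis, and Mozes \cite{EMM}, and the cancellation comes from a device of Venkatesh \cite{Ve}.

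Section \ref{sec:prelim} collects facts about Weil representations. The lifts are defined in Section \ref{sec:lifts}, where we also find their norms. Section \ref{sec:Fourier} derives pointwise bounds from Fourier expansions, and Section \ref{sec:elliptic} derives the exact formula from the expansion of $F$ around a point of $\B$. Theorem \ref{thm:main} is proven in Section \ref{sec:period} and its corollaries in Section \ref{sec:cor}.

\section{Weil representations, Laguerre polynomials, and heights}\label{sec:prelim}

\subsection{Notation}
Set $m:=n+1$. Let $\OO$ and $\OO_0$ be the rings of integers of $E$ and $E_0$, let $\A$ be the adeles of $E_0$, and let $\eta$ be the quadratic character of $E/E_0$. Put $G:=\U(V)$ and $H:=\U(W)$, where $W=E^2$ carries the skew-hermitian form $c_1\overline{c_2'}-c_2\overline{c_1'}$ and $H$ acts on the right. Thus $H$ consists of the products $\alpha h$ of a scalar $\alpha$ from $E$ and a matrix $h$ from $\GL_2$ with $\alpha\overline\alpha\det h=1$. The quotients $[G]:=G(E_0)\backslash G(\A)$ and $[H]$ are given their invariant probability measures. Since $d\geq2$, the first of them is compact.

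Fix a purely imaginary $\vartheta\in E^\times$ and set $Q(c_1,c_2):=\vartheta(c_1\overline{c_2}-c_2\overline{c_1})\in E_0$. At the $i$-th infinite place we choose complex linear coordinates $p_i,q_i$ on $W$ which diagonalize $\operatorname{SO}(2)$ and satisfy
\[
Q=|p_i|^2-|q_i|^2.
\]
We abbreviate $p:=(p_1,\dots,p_d)$ and $H_\infty:=\U(1,1)^d$.

We fix a small $\varepsilon>0$ and write $A\prec B$ if $A\ll k^{C\varepsilon}B$ with $C$ depending only on $n$ and $d$. Implied constants may depend on $\varepsilon$, $\sigma$, and the fixed data, but not on $k$, $f$, or $\xi$. We may and do assume that $k$ is large.

\subsection{The Fock model}
Fix a unitary Hecke character $\chi$ of $E$ extending $\eta^m$. Let $\omega$ be the associated Weil representation of $G(\A)\times H(\A)$ on $\mathcal S(V(\A))$ \cite{Ku2}, and set
\[
\theta(\gamma,h;\varphi):=\sum_{x\in V}\big(\omega(\gamma,h)\varphi\big)(x).
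\]
At the first place, the Hermite functions are identified with polynomials in variables $a_0,\dots,a_n$ and $b_0,\dots,b_n$ (see \cite{Ho}). The $a_j$ belong to the tensor product of $V$ with the $p_1$-axis, the $b_j$ to its tensor product with the $q_1$-axis, and the index $0$ marks the negative line of $V$. The Gaussian is the polynomial $1$, and differentiation is adjoint to multiplication. The raising operators of $\U(n,1)$ and of $\U(1,1)$, respectively, act as
\begin{equation}\label{eqn:Fock}
X_j=a_0a_j+\frac{\partial^2}{\partial b_0\partial b_j}\quad(1\leq j\leq n),\qquad R=a_0b_0+\sum_{j=1}^n\frac{\partial^2}{\partial a_j\partial b_j},
\end{equation}
and the lowering operators are their adjoints $X_j^*$ and $R^*$. For $\ell\in\N_0$ and $J\in\N_0^n$, define the unit vectors
\[
e_{\ell,J}:=\frac{a_0^\ell a_1^{J_1}\cdots a_n^{J_n}}{\sqrt{\ell!\,J!}}.
\]
Up to a fixed shift, $e_{\ell,J}$ has weight $\ell-|J|$ under the rotations of the $p_1$-axis. We view $e_{\ell,J}$ as an adelic Schwartz function by taking the Gaussian at the other infinite places and a fixed factorizable $\varphi_\fin=\otimes_v\varphi_v$ at the finite places. The level of $X$ is assumed to fix $\varphi_\fin$.

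\subsection{Doubling}
Let $\bG$ be the unitary group of $W\oplus(-W)$, so that $\bG_\infty=\U(2,2)^d$, and let $\iota:H\times H\to\bG$ be the inclusion. The Weil representation $\Omega$ of $G\times\bG$ is realized on $\mathcal S((V\otimes W)(\A))$. Here $G$ acts linearly, and the Levi subgroup $\GL(W)$ stabilizing the diagonal and the antidiagonal acts by
\begin{equation}\label{eqn:Levi}
\Omega(a)\Phi(\bx)=\chi(\det a)|\det a|_E^{\frac m2}\Phi(\bx a).
\end{equation}
Put $\boldsymbol\theta(\gamma,\bg;\Phi):=\sum_{\bx\in V\otimes W}\Omega(\gamma,\bg)\Phi(\bx)$. If $\tau$ denotes the Schr\"odinger representation of the Heisenberg group of $V\otimes W$ and $\Phi_\varphi(\bx):=\langle\tau(\bx)\varphi,\varphi\rangle$, then we have the doubling identity (see \cite{Ku2} and \cite[Section 2]{Li})
\begin{equation}\label{eqn:doubling}
\theta(\gamma,h;\varphi)\overline{\theta(\gamma,h';\varphi)}=\overline{\chi(\det h')}\,\boldsymbol\theta\big(\gamma,\iota(h,h');\Phi_\varphi\big).
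\end{equation}
For $\Phi=\Phi_0:=\Phi_{e_{0,0}}$ we simply write $\boldsymbol\theta(\gamma,\bg)$.

For $T\geq1$, let $\ba_T\in\GL(W)$ be the dilation of the $p_1$-axis by $\sqrt T$. Use primes for the coordinates on the second copy of $W$. After possibly changing the sign of $p_1'$, the element $\ba_T\in\bG_\infty$ multiplies $p_1-p_1'$ by $\sqrt T$, divides $p_1+p_1'$ by $\sqrt T$, and fixes all other coordinates.

\begin{lemma}\label{lem:Mehler}
For $0\leq r<1$ and $T=\frac{1+r}{1-r}$ we have, with convergence in the Schwartz space,
\[
\sum_{\ell,J}r^{\ell+|J|}\Phi_{e_{\ell,J}}=\left(1-r^2\right)^{-\frac m2}\Omega(\ba_T)\Phi_0.
\]
\end{lemma}

\begin{proof}
Both sides factor over the $m$ variables $a_j$. For one variable and a suitably scaled coordinate $x\in\C$, the diagonal matrix coefficient of the $\ell$-th Hermite function is $e^{-|x|^2/2}L_\ell(|x|^2)$, with $L_\ell$ the Laguerre polynomial. The generating function of the $L_\ell$ gives
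\[
\sum_{\ell\geq0}r^\ell e^{-\frac{|x|^2}2}L_\ell\!\left(|x|^2\right)=\frac{e^{-\frac{T|x|^2}2}}{1-r}=\left(1-r^2\right)^{-\frac12}\sqrt T\,e^{-\frac{T|x|^2}2},
\]
which agrees with \eqref{eqn:Levi}. The series converges since the Schwartz seminorms of Hermite functions grow polynomially.
\end{proof}

\subsection{Heights}
Let $\|\cdot\|_i$ be the Euclidean norm in the coordinates at the $i$-th place. For $h\in H_\infty$ and $\bg\in\bG_\infty$ define
\[
Y(h):=\max_{0\neq v\in\OO^2}\prod_{i=1}^d\|vh\|_i^{-2},\qquad
\hgt(\bg):=\max_{\substack{0\neq(v,v')\in\OO^4\\ Q(v)=Q(v')}}\prod_{i=1}^d\|(v,v')\bg\|_i^{-1}.
\]
By reduction theory both are $\gg1$, and directly from the definitions we have
\begin{equation}\label{eqn:crude}
\hgt\big(\iota(h,h')\ba_T\big)^2\leq T\max\big(Y(h),Y(h')\big).
\end{equation}

\section{Construction of the lifts}\label{sec:lifts}

Let $\Pi$ be a cuspidal representation of $\GL_2(\A)$ with central character of finite order and $\Pi\not\cong\Pi\otimes\eta$, whose infinite components are the discrete series of weights $k+1-n,m,\dots,m$. Let $\xi$ be a unitary Hecke character of $E$ extending the central character. We assume that the conductors of $\Pi$ and $\xi$ divide a fixed ideal. Let $f\in\Pi$ be a unit vector which is new at the finite places and of extremal weight at the infinite places, and define a cusp form on $[H]$ by
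\[
g(\alpha h):=\xi(\alpha)f(h).
\]
We say that $\xi$ is \emph{compatible} with $f$ if $g$ transforms under the rotations of all the axes $p_i,q_i$ in the same way as $e_{k,0}$, and we assume this from now on. By \eqref{eqn:Fock} we have $[R^*,R]e_{k,0}=(k+1-n)e_{k,0}$, so that $g$ is a lowest weight vector at the first place, i.e., $R^*g=0$. We set
\[
\Theta(\varphi)(\gamma):=\int_{[H]}\theta(\gamma,h;\varphi)\overline{g(h)}\,dh,\qquad F:=\Theta(e_{k,0}),\qquad F_J:=\Theta\!\left(e_{k+|J|,J}\right).
\]
The function $F$ is the \emph{Kudla lift} of $(f,\xi)$.

\begin{lemma}\label{lem:holo}
The function $F$ is a holomorphic modular form of weight $k$, and
\[
X^JF=\sqrt{\frac{(k+|J|)!\,J!}{k!}}\,F_J.
\]
Moreover $\Theta(e_{\ell,J})=0$ unless $\ell=k+|J|$.
\end{lemma}

\begin{proof}
Since $R^*g=0$, integration by parts shows that $\Theta\circ R=0$. By \eqref{eqn:Fock},
\[
X_j^*a_0^k=a_0^kb_0b_j=R\!\left(a_0^{k-1}b_j\right),\qquad\left[X_j^*,X_j\right]a_0^k=ka_0^k.
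\]
Hence $X_j^*F=0$ and $F$ has scalar weight $k$. The formula for $X^JF$ holds because $X_j$ acts as multiplication by $a_0a_j$ on polynomials in $a_0,\dots,a_n$. The last claim follows by comparing weights under the rotations of the $p_1$-axis.
\end{proof}

The image of $[H]$ in $[\operatorname{PGL}_2]$ is the subset on which $\eta\circ\det=1$. As $\Pi\not\cong\Pi\otimes\eta$, it follows that $\|g\|_2=1$ and that the matrix coefficient $\langle g(\,\cdot\,h),g\rangle$ is the product of the normalized local matrix coefficients $\kappa_v(h_v)$ of $f\otimes\xi$. We define
\begin{equation}\label{eqn:Z}
Z_v:=\int_{H(E_{0,v})}\langle\omega(h)\varphi_v,\varphi_v\rangle\overline{\kappa_v(h)}\,dh,\qquad Z:=\prod_{v\in S}Z_v,
\end{equation}
where $\varphi_v$ denotes the component of $e_{k,0}$ at $v$. Since $k$ is even, all weights of $\Pi$ have the same parity, so $\Pi$ is tempered by \cite{Bl}. In particular, these integrals converge absolutely.

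\begin{lemma}\label{lem:norm}
We have $\|F\|^2\asymp\frac Zk$.
\end{lemma}

\begin{proof}
The Rallis inner product formula states that $\|F\|^2=c\prod_vZ_v$ for a constant $c>0$; see \cite[Section 2]{Li}, and \cite{Ic} for the Siegel--Weil formula which it requires if $m=4$. For finite $v\notin S$, the integral $Z_v$ is the value at $\frac n2$ of a tempered Euler factor of degree four, divided by Euler factors of powers of $\eta$ at $n$ and $n+1$. As $n\geq3$, the product of these is $\asymp1$. The infinite places other than the first contribute a positive constant. At the first place, the two matrix coefficients on $\SU(1,1)$ are $(\cosh t)^{-k-m}$ and $(\cosh t)^{-k-1+n}$ in Cartan coordinates. This place therefore contributes a constant multiple of
\[
\int_0^\infty(\cosh t)^{-2k-2}\sinh(2t)\,dt=\frac1k.\qedhere
\]
\end{proof}

\section{Fourier expansions}\label{sec:Fourier}

\subsection{The newform}
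The next lemma is where the Hecke theory of $f$ enters the error term. Over $\mathbb Q$ the bound is due to Xia \cite{Xi}, whose argument we follow.

\begin{lemma}\label{lem:sup}
For $h\in H_\infty$ and $h_\fin$ in a fixed compact set we have $g(hh_\fin)\prec k^{\frac14}$. If $Y(h)\geq k^{1+\varepsilon}$, then $g(hh_\fin)\ll_A(kY(h))^{-A}$ for every $A$.
\end{lemma}

\begin{proof}
Move $hh_\fin$ into a Siegel set of $\GL_2$, with coordinates $x_i,y_i$ and $y:=\prod y_i\asymp Y(h)$. Writing $k_i$ for the weights of $f$, the Fourier expansion gives
\[
|g(hh_\fin)|\leq\sum_{\nu\neq0}|c(\nu)|\prod_{i=1}^dw_{k_i}\big(|\nu_i|y_i\big),\qquad w_\kappa(u):=\frac{(4\pi u)^{\frac\kappa2}e^{-2\pi u}}{\sqrt{\Gamma(\kappa)}},
\]
where $\nu$ runs through a fixed fractional ideal of $E_0$. We have $c(\nu)\ll k^\varepsilon|N\nu|^{-\frac12+\varepsilon}$. This follows from temperedness, the bound for Whittaker functions of bounded level \cite[Section 3.2]{MV}, and the lower bound $L(1,\operatorname{Ad}\Pi)\gg k^{-\varepsilon}$ (see \cite{HL}, and \cite{BH} for number fields).

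Put $u_i:=|\nu_i|y_i$, so that $|N\nu|^{-\frac12}=y^{\frac12}\prod u_i^{-\frac12}$. By Stirling's formula, $\prod u_i^{-\frac12}w_{k_i}(u_i)$ is $O(k^{-\frac14})$. It decays faster than any power of $k$ and of $\max u_i$ outside of the box
\[
|4\pi u_1-k_1|\leq k^{\frac12+\frac\varepsilon{2d}},\qquad u_i\leq k^{\frac\varepsilon{2d}}\quad(i\geq2).
\]
The box contains $\prec1+\frac{\sqrt k}y$ values of $\nu$. Since $\prod u_i\gg y$, it contains none if $Y(h)\geq k^{1+\varepsilon}$, which gives the second claim. In the remaining range the sum is
\[
\prec y^{\frac12}k^{-\frac14}\left(1+\frac{\sqrt k}y\right)\prec k^{\frac14}.\qedhere
\]
\end{proof}

\subsection{The doubled theta function}
For $\gamma,\gamma'\in G(\A)$ we set
\[
D(\bg):=\boldsymbol\theta(\gamma,\bg)-\boldsymbol\theta(\gamma',\bg).
\]

\begin{lemma}\label{lem:growth}
For $\bg\in\bG_\infty$ and $\bg_\fin$ in a fixed compact set we have $D(\bg\bg_\fin)\ll\hgt(\bg)^m$, uniformly in $\gamma$ and $\gamma'$. The same bound holds for every fixed left-invariant derivative of $D$.
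\end{lemma}

\begin{proof}
We may take $\gamma$ and $\gamma'$ in a compact set. By reduction theory, $\bg\bg_\fin\in\bG(E_0)\,a\,c$, where $c$ lies in a fixed compact set and $a\in\GL(W)$ equals $\operatorname{diag}(t_1,t_2)$ at every infinite place, with $t_1\geq t_2\geq1$. The element $a$ contracts a rational isotropic line by the factor $t_1$ at each of these places. Since the class number of $E$ is finite, this implies $t_1^d\ll\hgt(\bg)$. By \eqref{eqn:Levi},
\[
|D(\bg\bg_\fin)|=(t_1t_2)^{dm}\Bigg|\sum_{(x_1,x_2)\in V^2}\Phi(t_1x_1,t_2x_2)\Bigg|,\qquad\Phi:=\Omega(\gamma,c)\Phi_0-\Omega(\gamma',c)\Phi_0.
\]
The functions $\Phi$ form a bounded family in the Schwartz space, and $\Phi(0,0)=0$ because $G$ acts linearly. Hence the sum is $O(t_2^{-dm})$, and $D(\bg\bg_\fin)\ll t_1^{dm}$. Differentiating only replaces $\Phi_0$ by another Schwartz function.
\end{proof}

\section{Elliptic expansions}\label{sec:elliptic}

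We now relate the local averages of $|F|^2$ to the periods
\[
\mathcal P(\gamma,T):=\int_{[H]}\int_{[H]}\boldsymbol\theta\big(\gamma,\iota(h,h')\ba_T\big)\overline{g(h)}g(h')\overline{\chi(\det h')}\,dh\,dh'.
\]
They converge absolutely since $g$ is a cusp form.

\begin{lemma}\label{lem:key}
For $\gamma\in G(\A)$ and $\sigma\geq n$ we have
\[
A_\sigma|F|^2(\gamma)=\frac{2\sigma\,\Gamma(k+\sigma-n+1)}{k!\,\Gamma(\sigma-n+1)}\int_0^1r^{k+1}\left(1-r^2\right)^{\sigma-1-\frac m2}\mathcal P\!\left(\gamma,\frac{1+r}{1-r}\right)dr.
\]
\end{lemma}

\begin{proof}
Let $\gamma_w\in\SU(n,1)$ be the transvection taking $0$ to $w\in\B$. By Lemma \ref{lem:holo}, $F$ is holomorphic of weight $k$, so its Taylor expansion around $\gamma$ reads
\[
|F(\gamma\gamma_w)|=\left(1-|w|^2\right)^{\frac k2}\Bigg|\sum_J\frac{X^JF(\gamma)}{J!}w^J\Bigg|.
\]
The monomials are orthogonal for every radial weight, and
\[
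\int_\B\left|w^J\right|^2\left(1-|w|^2\right)^sdw=\frac{\pi^nJ!\,\Gamma(s+1)}{\Gamma(s+|J|+n+1)}.
\]
Taking $s=k+\sigma-n$ and inserting the formula for $X^JF$, we obtain
\begin{equation}\label{eqn:Parseval}
A_\sigma|F|^2(\gamma)=\frac{\Gamma(\sigma+1)\Gamma(k+\sigma-n+1)}{k!\,\Gamma(\sigma-n+1)}\sum_J\frac{(k+|J|)!}{\Gamma(k+|J|+\sigma+1)}|F_J(\gamma)|^2.
\end{equation}
Next apply \eqref{eqn:doubling} to each $e_{\ell,J}$, sum by means of Lemma \ref{lem:Mehler}, and integrate against $\overline{g(h)}g(h')$. By the last part of Lemma \ref{lem:holo}, this yields
\begin{equation}\label{eqn:generating}
\sum_Jr^{k+2|J|}|F_J(\gamma)|^2=\left(1-r^2\right)^{-\frac m2}\mathcal P\!\left(\gamma,\frac{1+r}{1-r}\right).
\end{equation}
The claim follows from \eqref{eqn:Parseval}, \eqref{eqn:generating}, and the beta integral
\[
\frac{(k+|J|)!}{\Gamma(k+|J|+\sigma+1)}=\frac2{\Gamma(\sigma)}\int_0^1r^{k+1}r^{k+2|J|}\left(1-r^2\right)^{\sigma-1}dr.
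\]
Summation and integration may be interchanged because all terms are non-negative.
\end{proof}

\section{Bounding the periods and the proof of Theorem \ref{thm:main}}\label{sec:period}

Set $I(T):=\mathcal P(\gamma,T)-\mathcal P(\gamma',T)$. From \eqref{eqn:crude} and Lemmas \ref{lem:sup} and \ref{lem:growth} we get
\begin{equation}\label{eqn:poly}
I(T)\ll(kT)^m\qquad(T\geq1).
\end{equation}
In the next two subsections we improve this in the range
\begin{equation}\label{eqn:range}
k^{1-\varepsilon}\leq T\leq k^{1+\varepsilon}.
\end{equation}

Since the levels are fixed, $I(T)$ is a fixed finite linear combination of integrals over $(\Lambda\backslash H_\infty)^2$, in each of which the finite components of $h$ and $h'$ are frozen. Here $\Lambda\subset\SL_2(\OO_0)$ is a fixed congruence subgroup. It suffices to treat one of these integrals, which we again write as
\[
I(T)=\iint D\big(\iota(h,h')\ba_T\big)g_1(h)g_2(h')\,dh\,dh'.
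\]
The functions $g_1$ and $g_2$ have $L^2$-norm $O(1)$ and satisfy the bounds of Lemma \ref{lem:sup}. The function $D$ lives on $\bL\backslash\bG_\infty$, where $\bL\supset\iota(\Lambda\times\Lambda)$ is a fixed congruence subgroup of the special unitary group which preserves $\OO^4$. We put
\[
\mathcal Y:=\left\{h\in\Lambda\backslash H_\infty:Y(h)\leq k^{1+\varepsilon}\right\}.
\]

\subsection{The contribution of the cusp}
We first need an unfolding estimate.

\begin{lemma}\label{lem:unfold}
Let $j\in E_0$ and let $\mathcal B\subset\C^d$ be measurable. Assume that the conjugates of $j$ and the points of $\mathcal B$ are $O(k^2)$. Then the set of $h\in\mathcal Y$ for which some $0\neq v\in\OO^2$ satisfies $Q(v)=j$ and $p(vh)\in\mathcal B$ has measure $\prec\vol(\mathcal B)$.
\end{lemma}

\begin{proof}
We unfold over each $\Lambda$-orbit of vectors $v=(c_1,c_2)$.

Suppose that $j\neq0$. The map $h\mapsto p(vh)$ sends Haar measure on $H_\infty$ to a constant multiple of $|Nj|^{-1}$ times Lebesgue measure on the set where $|p_i|^2\geq j_i$ for all $i$. So each orbit contributes $O(|Nj|^{-1}\vol(\mathcal B))$. The module $\OO_0c_1+\OO_0c_2\subset\OO$ has index ideal equal to $j$ times a fixed fractional ideal. Together with $j$, it determines $v$ up to $\SL_2(\OO_0)$. The number of submodules of $\OO$ with index ideal $\mathfrak j$ is $\sum_{\mathfrak d\mid\mathfrak j}N\mathfrak d$, and hence there are $O(|Nj|^{1+\varepsilon})$ orbits.

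If $j=0$, then each orbit contains a vector $\alpha v_0$, where $v_0\in\OO_0^2$ represents one of the finitely many cusps and $\alpha$ lies in a fixed fractional ideal of $E$. As $\OO_0^\times$ has finite index in $\OO^\times$, each ideal $(\alpha)$ accounts for $O(1)$ orbits. Modulo the stabilizer of $v_0$ in $\Lambda$, the map $h\mapsto p(v_0h)$ sends Haar measure to a multiple of Lebesgue measure. The orbit therefore contributes $O(N_{E/\mathbb Q}(\alpha)^{-1}\vol(\mathcal B))$. For $h\in\mathcal Y$ only those $\alpha$ with $N_{E/\mathbb Q}(\alpha)\leq k^{O(1)}$ can occur, so that the total is $O(\log(k)\vol(\mathcal B))$.
\end{proof}

For $\rho>0$ define
\[
\mathcal E(\rho):=\left\{(h,h')\in\mathcal Y^2:\hgt\big(\iota(h,h')\ba_T\big)\geq\rho^{-1}\right\}.
\]

\begin{lemma}\label{lem:cusp}
Assume \eqref{eqn:range}. The set $\mathcal E(\rho)$ is empty unless $\rho\succ k^{-\frac12}$, and
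\[
\iint_{\mathcal E(\rho)}|g_1(h)g_2(h')|\,dh\,dh'\prec\rho^6+\rho^4k^{-\frac14}.
\]
\end{lemma}

\begin{proof}
Both claims are trivial for $\rho\geq k^{-2\varepsilon}$, so we assume that $\rho<k^{-2\varepsilon}$. Put $T_1:=T$ and $T_i:=1$ for $i\geq2$, and let
\[
\lambda(h):=\min_{0\neq v\in\OO^2}\prod_{i=1}^d\left(|p_i(vh)|^2+T_i|q_i(vh)|^2\right)^{\frac12}.
\]
The square of the product is at least $|NQ(v)|\gg1$ if $Q(v)\neq0$, and it is $\gg T/Y(h)$ if $Q(v)=0$. Thus $\lambda\succ1$ on $\mathcal Y$.

We begin by showing that
\begin{equation}\label{eqn:lambda}
\int_{\mathcal Y}|g_1(h)|^2\lambda(h)^{-2}dh\prec k^{-\frac14}.
\end{equation}
Suppose that $\lambda(h)\leq L$ with $1\leq L\leq k^{\frac18}$. After multiplication by a unit, a minimizing vector satisfies $p_i(vh)\ll L^{\frac1d}$ and $q_i(vh)\ll L^{\frac1d}T_i^{-\frac12}$. This leaves $O(L^2)$ values of $j=Q(v)$. For each of them, $p(vh)$ lies in the set given by $0\leq|p_i|^2-j_i\ll L^{\frac2d}T_i^{-1}$, which has volume $O(L^2/T)$. By Lemma \ref{lem:unfold}, the set of $h\in\mathcal Y$ with $\lambda(h)\leq L$ has measure $\prec L^4/k$, and by Lemma \ref{lem:sup} the integral of $|g_1|^2$ over it is $\prec L^4k^{-\frac12}$. Summing dyadically up to $L=k^{\frac18}$, and using $\|g_1\|_2\ll1$ where $\lambda>k^{\frac18}$, we get \eqref{eqn:lambda}.

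Now let $(h,h')\in\mathcal E(\rho)$. Choose $(v,v')$ attaining the height, and multiply it by a unit so that its norms at the $d$ places are comparable. The coordinates $(p,q)$ of $vh$ and $(p',q')$ of $v'h'$ then satisfy
\begin{equation}\label{eqn:box}
q_i,q_i'\ll\rho^{\frac1d},\qquad p_i,p_i'\ll\rho^{\frac1d}T_i^{\frac12},\qquad p_i-p_i'\ll\rho^{\frac1d}T_i^{-\frac12}.
\end{equation}
If $v'=0$, then $Q(v)=0$ and so $|q_i|=|p_i|\ll\rho^{\frac1d}T_i^{-\frac12}$. This gives $Y(h)\gg T\rho^{-2}$, contradicting $h\in\mathcal Y$. Hence $v'\neq0$, and likewise $v\neq0$. In particular $1\prec\lambda(h)\ll\rho\sqrt T$, which is the first claim.

Let $\mathcal N(h)$ be the number of $0\neq v\in\OO^2$ for which $vh$ lies in the convex body given by the bounds for $q_i$ and $p_i$ in \eqref{eqn:box}. This body has volume $\asymp\rho^4T$. Up to constants it is stable under multiplication by an integral basis of $E$, so the successive minima of $\OO^2h$ fall into two blocks of $2d$ comparable numbers, of sizes $\lambda_1\leq\lambda_2$. We have $\lambda(h)\ll\lambda_1^d\rho\sqrt T$, and Minkowski's second theorem gives $(\lambda_1\lambda_2)^{-2d}\asymp\rho^4T$. Consequently
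\begin{equation}\label{eqn:N}
\mathcal N(h)\ll\lambda_1^{-2d}+(\lambda_1\lambda_2)^{-2d}\ll\rho^2T\lambda(h)^{-2}+\rho^4T.
\end{equation}
Once $h$ and $v$ are fixed, $Q(v')$ is determined and \eqref{eqn:box} confines $p'$ to a set of volume $O(\rho^2/T)$. By Lemma \ref{lem:unfold}, the fiber of $\mathcal E(\rho)$ over $h$ therefore has measure $\prec\mathcal N(h)\rho^2/T$. With \eqref{eqn:lambda} and \eqref{eqn:N} we find that
\[
\iint_{\mathcal E(\rho)}|g_1(h)|^2dh\,dh'\prec\rho^4k^{-\frac14}+\rho^6.
\]
By symmetry the same bound holds for $|g_2(h')|^2$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

By \eqref{eqn:crude} and Lemmas \ref{lem:sup} and \ref{lem:growth}, the complement of $\mathcal Y^2$ contributes $O(k^{-A})$ to $I(T)$, even with absolute values inserted. On $\mathcal Y^2$, Lemmas \ref{lem:growth} and \ref{lem:cusp} show that the points of height between $\rho^{-1}$ and $2\rho^{-1}$ contribute, again in absolute value,
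\begin{equation}\label{eqn:dyadic}
\prec\rho^{5-n}+\rho^{3-n}k^{-\frac14}.
\end{equation}
Summing over dyadic $\rho$ with $k^{-\frac12}\prec\rho\ll1$, we conclude that
\begin{equation}\label{eqn:n4}
I(T)\prec k^{\frac{n-3}2-\frac14}\qquad(n\geq4).
\end{equation}

\subsection{Cancellation for $n=3$}
If $n=3$, then \eqref{eqn:dyadic} gives no saving for $\rho\asymp1$, and we exploit the oscillation of $g_1$ and $g_2$ instead. Let $\bG_1$ be the group $\SU(2,2)$ at the first place. For a function $\Xi$ on $\bL\backslash\bG_\infty$, let $\mathcal S(\Xi)$ be the sum of the suprema of its left-invariant derivatives up to a sufficiently large fixed order, and let $\Xi^0$ be its projection to the $\bG_1$-invariant vectors in $L^2$. By strong approximation, $\Xi^0$ is the average of $\Xi$ over the fibers of the determinant $\bL\backslash\bG_\infty\to\U(1)^d$. Since $\bG_1$ has real rank two, its matrix coefficients decay uniformly \cite{Oh}: there is a constant $0<c<1$ with
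\begin{equation}\label{eqn:mixing}
\big\langle\Xi_1(\,\cdot\,u),\Xi_2\big\rangle=\left\langle\Xi_1^0,\Xi_2^0\right\rangle+O\!\left(\|u\|^{-c}\mathcal S(\Xi_1)\mathcal S(\Xi_2)\right)\qquad(u\in\bG_1).
\end{equation}
The following is an effective case of a theorem of Eskin and McMullen \cite{EM}, and we use their method.

\begin{lemma}\label{lem:equi}
There exists $c'>0$ such that, with respect to the invariant probability measures,
\[
\iint\Xi\big(\iota(h,h')\ba_T\big)\,dh\,dh'=\int_{\bL\backslash\bG_\infty}\Xi+O\!\left(T^{-c'}\mathcal S(\Xi)\right).
\]
\end{lemma}

\begin{proof}
Let $P\subset\bG_\infty$ be the parabolic subgroup on which $x\mapsto\ba_T^{-1}x\ba_T$ does not expand. The involution with fixed group $\iota(H_\infty^2)$ inverts $\ba_T$. Hence the Lie algebras of $\iota(H_\infty^2)$ and $P$ span that of $\bG_\infty$.

For $M\geq1$, insert a smooth cutoff to $Y(h),Y(h')\ll M$ which is invariant under the center of $H_\infty^2$. Then replace $\ba_T$ by $x\ba_T$, and average $x$ against a smooth probability density on a ball of radius $M^{-1}$ about the identity in $P$. Each step changes the integral by $O(M^{-1}\mathcal S(\Xi))$. By the spanning property, the result equals $\langle\Xi(\,\cdot\,\ba_T),\phi\rangle$ for a smooth function $\phi$ with $\mathcal S(\phi)\ll M^{O(1)}$. The determinant maps the center of $H_\infty^2$ onto $\U(1)^d$, so $\phi^0$ is a constant, equal to $1+O(M^{-1})$. Now apply \eqref{eqn:mixing} and take $M$ to be a small power of $T$.
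\end{proof}

\begin{lemma}\label{lem:n3}
Suppose that $n=3$. There exists $\delta_0>0$, independent of $\varepsilon$, such that $I(T)\prec k^{-\delta_0}$ in the range \eqref{eqn:range}.
\end{lemma}

\begin{proof}
Let $1\leq U,L\leq\sqrt k$ be parameters. Let $\beta$ be the convolution of the indicator function of $\{\hgt\leq U\}$ with a fixed smooth compactly supported probability density on $\bG_\infty$. The function $(1-\beta)D$ is supported where $\hgt\gg U$, so by \eqref{eqn:dyadic} its contribution to $I(T)$ is $\prec U^{-2}+k^{-\frac14}$. Denote by $I_0$ the contribution of $D_0:=\beta D$. By Lemma \ref{lem:growth} we have $\mathcal S(D_0)\ll U^4$.

Let $\mathbf r(t)\in\iota(H_\infty^2)\cap\bG_1$ be the rotation $(p_1,p_1')\mapsto(e^{it}p_1,e^{-it}p_1')$. Right translation by $\mathbf r(t)$ multiplies $g_1(h)g_2(h')$ by $e^{i\ell t}$, where $|\ell|=2k+O(1)$. Put
\[
u(s):=\ba_T^{-1}\mathbf r\!\left(\tfrac sT\right)\ba_T,\qquad\Psi(\bg):=\frac1L\int_0^LD_0\big(\bg u(s)\big)e^{\frac{i\ell s}T}ds.
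\]
A change of variables shows that $I_0$ is unchanged if $D_0$ is replaced by $\Psi$. In the coordinates $p_1\pm p_1'$, the matrix $u(s)$ has diagonal entries $\cos(\frac sT)$ and off-diagonal entries $iT^{\pm1}\sin(\frac sT)$. Thus $\|u(s)\|\asymp1+|s|$ for $|s|\leq L$, and $\mathcal S(|\Psi|^2)\ll(UL)^{O(1)}$. The Cauchy--Schwarz inequality and Lemma \ref{lem:equi} give
\[
|I_0|^2\ll\iint\left|\Psi\big(\iota(h,h')\ba_T\big)\right|^2dh\,dh'\ll\|\Psi\|_2^2+(UL)^{O(1)}T^{-c'}.
\]
Expanding the square and using \eqref{eqn:mixing}, we obtain
\[
\|\Psi\|_2^2\ll U^8\Bigg|\frac1L\int_0^Le^{\frac{i\ell s}T}ds\Bigg|^2+\frac{U^8}{L^2}\int_0^L\int_0^L\frac{ds\,ds'}{(1+|s-s'|)^c}\prec U^8L^{-c},
\]
since $T\prec|\ell|$. The lemma follows by taking $L$ to be a small power of $k$ and $U:=L^{\frac c{16}}$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
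Put $\delta_0:=\frac14$ if $n\geq4$, and take $\delta_0$ from Lemma \ref{lem:n3} if $n=3$. Let $0<\delta<\delta_0$. By \eqref{eqn:n4} and Lemma \ref{lem:n3}, we may fix $\varepsilon$ so small that
\[
I(T)\ll k^{\frac{n-3}2-\delta}
\]
in the range \eqref{eqn:range}, uniformly in $\gamma$ and $\gamma'$. With $T=\frac{1+r}{1-r}$, Lemma \ref{lem:key} gives
\[
A_\sigma|F|^2(\gamma)-A_\sigma|F|^2(\gamma')\ll k^{\sigma-n}\int_0^1r^{k+1}\left(1-r^2\right)^{\sigma-1-\frac m2}|I(T)|\,dr.
\]
For $T<k^{1-\varepsilon}$ we have $r^k\leq\exp(-k^\varepsilon)$, so this range is negligible by \eqref{eqn:poly}. Again by \eqref{eqn:poly}, the range $T>k^{1+\varepsilon}$ contributes $O(k^{C-\varepsilon\sigma})$ with $C$ independent of $\sigma$, and this is $O(k^{-2})$ once $\sigma$ is large. By the beta integral, the range \eqref{eqn:range} contributes
\[
\ll k^{\sigma-n}\,k^{\frac m2-\sigma}\,k^{\frac{n-3}2-\delta}=k^{-1-\delta}.
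\]
Integrating over $\gamma'\in[G]$, we arrive at $A_\sigma|F|^2(\gamma)=\|F\|^2+O(k^{-1-\delta})$. It remains to divide by $\|F\|^2$ and to use Lemma \ref{lem:norm}.
\end{proof}

\section{Zero divisors and the proofs of Corollaries \ref{cor:mass} and \ref{cor:zeros}}\label{sec:cor}

In this section we rescale $F$ so that $\|F\|=1$.

\begin{proof}[Proof of Corollary \ref{cor:mass}]
For continuous $u$ and large $\sigma$, Theorem \ref{thm:main} gives
\[
\int_X(A_\sigma u)|F|^2d\mu=\int_Xu\,A_\sigma|F|^2d\mu=\int_Xu\,d\mu+O_{u,\sigma}\!\left(k^{-\delta}\right).
\]
Letting first $k\to\infty$ and then $\sigma\to\infty$ proves weak convergence. A Laplace eigenfunction $u$ is an eigenfunction of $A_\sigma$, whose eigenvalue tends to $1$ as $\sigma\to\infty$ and equals $1$ if $\int_Xu\,d\mu\neq0$. Fixing a large $\sigma$ for which this eigenvalue is non-zero gives the second claim.
\end{proof}

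We finish with the zeros, arguing as in \cite{SZ,Ru}.

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Work on one copy of $\B$ and set $u_k:=\frac1k\log|F|^2$. The Poincar\'e--Lelong formula reads
\[
\frac1k[\operatorname{div}F]=\omega_\B+\frac i{2\pi}\partial\overline\partial u_k,
\]
so it is enough to show that $u_k\to0$ in $L^1_{\mathrm{loc}}$. The mean value inequality gives $|F|^2\ll k^n$, and hence $u_k\leq o(1)$ uniformly. The functions $u_k-\log(1-|z|^2)$ are subharmonic. By \cite[Theorem 4.1.9]{Hor}, every subsequence has a further subsequence of one of two kinds. Either $u_k\to-\infty$ locally uniformly, or $u_k$ converges in $L^1_{\mathrm{loc}}$ to an upper semicontinuous function $u\leq0$, with $\limsup_k\sup_{\mathcal C}u_k\leq\sup_{\mathcal C}u$ for every compact set $\mathcal C$.

Unless we are in the second case with $u=0$, there is a ball on which $u_k\leq-c_0$ for some $c_0>0$ and all large $k$ in the subsequence. The mass of $|F|^2$ on this ball then tends to zero, contradicting Corollary \ref{cor:mass}.
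\end{proof}

\end{document}
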